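# Birkhoff's retrograde orbit conjecture for all mass ratios

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in the planar circular restricted three-body problem every symmetric retrograde orbit bounds a disk-like global surface of section. This holds around either primary, for every mass ratio and every energy below the first critical value. The open book is given by an explicit formula in terms of the orbit. The proof uses neither holomorphic curves nor computer assistance.

## 1. Introduction

Fix an energy below the first critical value and one of the two primaries. After Levi-Civita regularization, the bounded component of the energy surface around that primary is a three-sphere $\Sigma$. Its antipodal quotient is the regularized component $\mathbb{R}P^3$.

A *retrograde orbit* is a periodic orbit in this component that is symmetric about the line of the primaries and projects to a simple closed curve encircling the primary against the rotation. Birkhoff [B] constructed such orbits in 1915 by a shooting argument. He conjectured that the doubly covered retrograde orbit bounds a *disk-like global surface of section*. This is an embedded disk whose interior is transverse to the flow and is met by every other orbit in forward and backward time.

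**Previous results.**

- McGehee [M] constructed such a disk around the heavy primary when the other mass is small.
- Albers, Fish, Frauenfelder, Hofer and van Koert [AFFHK] obtained disk-like sections around a sufficiently light primary, using convexity and the theory of Hofer, Wysocki and Zehnder [HWZ]. Hryniewicz and Salomão [HS] showed that dynamical convexity implies the conjecture.
- Joung and van Koert [JK] treated a range of masses and energies by validated numerics.
- The strongest results are due to Liu and Salomão. They proved the conjecture at all subcritical energies for mass ratios sufficiently close to $1/2$ [LS1], for Hill's lunar problem [LS2], and for sufficiently small mass ratios [LS3].

We remove all restrictions on the masses.

**Theorem 1.** *Take any mass ratio in $(0,1)$, either primary, and any energy below the first critical value. Retrograde orbits exist. Let $\gamma$ be any one of them, and let $\tilde\gamma\subset\Sigma$ be the lift of its double cover.*

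*There are a smooth odd function $Z:\Sigma\to\mathbb C$ and a constant $c_0>0$ such that $0$ is a regular value, $Z^{-1}(0)=\tilde\gamma$, and along the regularized flow*
$$(\arg Z)'\ge c_0\quad\text{on }\Sigma\setminus\tilde\gamma .$$

*Consequently $\arg Z$ is an open book with binding $\tilde\gamma$, and all its pages are disk-like global surfaces of section. It descends to a rational open book of $\mathbb{R}P^3$ with binding $\gamma$.*

We do not prove dynamical convexity or uniqueness of the retrograde orbit. The argument needs neither.

**The idea.** Our construction has an analogue in Kim's work on the Euler problem of two fixed centers [K]. There the regularized flow splits into two oscillators. The exterior collision orbit, which Kim compares to the retrograde orbit, is the locus where one oscillator is at rest. The rotation of that oscillator determines the index of the orbit.

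The restricted three-body problem does not separate, but we can still construct a similar transverse oscillator. We extend the velocity of $\gamma$ to a vector field on the Hill region, and let $Z$ be the actual velocity minus this field.

Section 2 collects estimates on the potential. Section 3 shows that every retrograde orbit is roughly circular. Section 4 shows that the phase of $Z$ increases, and Section 5 finishes the proof. Decimal bounds are rounded in the safe direction.

## 2. The potential

Put the chosen primary, of mass $m\in(0,1)$, at $0\in\mathbb C$, and the other at $1$. The equations are $\ddot q+2i\dot q=\nabla\hat\Omega$ and $|\dot q|^2=2\hat\Omega-C$, where
$$\hat\Omega=\frac m{|q|}+\frac{|q|^2}2+(1-m)\Big(\frac1{|1-q|}-1-q_1\Big).$$
The energy is below the first critical value exactly when $2\hat\Omega<C$ somewhere on the segment $(0,1)$. In particular $C>0$.

Set $\delta=m/C$, $\omega=mC^{-3/2}$ and $\eta=(1-m)\omega^2$, so that $\omega^2=\eta+\delta^3$. Write $q=\delta Q$, $Q=re^{i\theta}$, $s=\cos\theta$ and $d=|1-\delta Q|$. After rescaling time,
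$$\ddot Q+2i\omega\dot Q=\nabla\Omega,\qquad |\dot Q|^2=v^2:=2\Omega-1,\qquad \Omega=\frac1r+\frac{\omega^2r^2}2+R,\tag{1}$$
$$R=\frac\eta{\delta^2}\Big(\frac1d-1-\delta Q_1\Big)=\eta\sum_{n\ge2}\delta^{n-2}r^nP_n(s).$$

The Legendre polynomial $P_n(\cos\theta)$ is a convex combination of the functions $\cos j\theta$, $0\le j\le n$. Hence $|aP_n+i\partial_\theta P_n|\le a$ for $a\ge n$.

Define
$$f=-\partial_r(rv^2)=-v^2-2r\Omega_r,\qquad \tau=2R_\theta,\qquad \Gamma=\frac\eta\delta(d^{-3}-1),\qquad R_1=\frac{\partial R}{\partial Q_1}.$$
Then $R_\theta=-Q_2\Gamma$. Let $v_0(r)$ and $f_0(r)$ be the values of $v$ and $f$ at $\theta=0$. Thus
$$rv_0^2=2-r+G(r),\qquad f_0=1-G',\qquad G(r)=\omega^2r^3+\frac{2\eta r^3}{1-\delta r}.$$
Subcriticality means
$$G(r_0)<r_0-2\quad\text{for some }r_0\in(2,1/\delta).\tag{2}$$

Since $(r-2)/r^3\le1/27$, we get $\delta<1/3$. Put $\varepsilon=\beta^2=\eta/(1-2\delta)$ with $\beta\ge0$. Then
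$$\omega^2+2\varepsilon<\tfrac1{27},\qquad \omega<0.1925,\qquad \beta<0.114,\qquad \varepsilon<0.013,\qquad \omega\ge0.935\beta.\tag{3}$$
The first inequality follows from (2). Minimizing $\omega^2=\varepsilon-2\varepsilon\delta+\delta^3$ over $\delta$ gives $\omega^2\ge\beta^2(1-1.09\beta)$, and the others follow.

We can now write
$$R=\varepsilon r^2\sum_{n\ge2}\lambda_n(r/2)^{n-2}P_n,\qquad \lambda_n=(1-2\delta)(2\delta)^{n-2},\qquad\sum\lambda_n=1.\tag{4}$$
Termwise, $|R|\le\varepsilon r^2$ for $r\le2$, and $|R_r|\le2\varepsilon r$ for $r\le4/3$. Likewise $\Gamma(r,0)=-R_{\theta\theta}(r,0)/r\le3\varepsilon r$ for $r\le1$.

**Lemma 2.** *The function $v_0^2$ has a first zero $\bar r\in(2,3)$, and the Hill region around the origin is $\{r\le\bar r,\ v^2\ge0\}$. Put $S=v_0^2-v^2$. The following hold for $r\le\bar r$.*

*(a) $S\ge0$, $f\ge f_0+3S$, $f_0>0$, and $rv_0\le1.225$.*

*(b) For $r\le2$, we have $f_0\ge1-r^2/9$ and $v_0^2\le 2/r-1+r^2/27$.*

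*(c) If $\tilde r\le r\le5/3$ and $\tilde r\le1.1$, the values of $-f+i\tau$ at $(r,\theta)$ and $(\tilde r,\theta)$ differ by at most $(r^2-\tilde r^2)/9$.*

*(d) Let $\Phi(a)=a(3+a)^2/(18+3a)$. If $0<a\le2$ and $r\ge a$, then $f_0\ge\sqrt{\Phi(a)}\,v_0$. In particular, $f_0\ge1.25v_0$ for $r\ge5/3$, and $f_0\ge1.44v_0$ for $r\ge2$.*

*(e) $\tau^2\le2S$ for $r\le2$, and $\tau^2\le4.23S$ for $r\ge2$.*

*(f) With $s^\pm=\max(\pm s,0)$,*
$$-\tfrac32\eta\delta r^2-3\eta rs^-\le\Gamma\le s^+\Gamma(r,0),\qquad -\tfrac32\eta\delta r^2-2\eta rs^-\le R_1\le s^+R_r(r,0).$$

*Proof.* (a) Since $G/r^3$ is nondecreasing, we may take $r_0\le3$. The convex function $2-r+G$ then has a first zero $\bar r\in(2,3)$. On $[0,\bar r]$ it has negative slope and is at most $2-2r/3$. This gives $f_0>0$ and $r^2v_0^2\le3/2$. The inequalities involving $S$ follow termwise from $P_n\le1$. The description of the Hill region follows.

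(b) Write $G=\sum_{n\ge3}G_nr^n$ with $G_n\ge0$, and let $g_n=\max_{r>0}(r-2)/r^n$. By (2), $\sum G_n/g_n<1$. So $G'$ is a nonnegative combination, of total weight less than one, of the functions
$$ng_nr^{n-1}=(1-1/n)^{n-1}(r/2)^{n-1}.\tag{5}$$
Each is at most $r^2/9$ on $[0,2]$.

(c) Termwise, the difference is at most $G'(r)-G'(\tilde r)$. For each function (5), the increment divided by $r^2-\tilde r^2$ is nondecreasing in both variables. It therefore suffices to take $(r,\tilde r)=(5/3,1.1)$, where $(r^2-\tilde r^2)/9>0.1741$. There is equality for $n=3$. The increment is less than $0.174$ for $n=4$, less than $0.161$ for $n=5$, and at most $(5/6)^{10}<0.162$ for $n\ge6$.

(d) The function $\Phi(y)=(1-y^2/9)^2/(2/y-1+y^2/27)$ is increasing. Write $G'(r)=y^2/9$ with $0<y<3$. If $y\le a$, use $v_0(r)\le v_0(a)$ and (b). If $y\ge a$, use $G'(u)\ge(yu/3r)^2$ for $u\ge r$ to get
$$rv_0^2=\int_r^{\bar r}f_0\le\int_r^{3r/y}\big(1-(yu/3r)^2\big)\,du=r\Big(\frac2y-1+\frac{y^2}{27}\Big).$$

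(e) The cosine coefficients of $R(r,\cdot)$ are nonnegative. Cauchy–Schwarz and $\sin^2j\theta\le2(1-\cos j\theta)$ give $R_\theta^2\le\kappa S$, where, with $z=\delta r$,
$$\kappa(r)=-R_{\theta\theta}(r,0)=\eta r^2\frac{3-3z+z^2}{(1-z)^3}.$$
The inequality $\Omega_r(r,0)<0$ is equivalent to $\kappa<(1+z+z^2)/r$. Since $z\le r/3$, this gives $\kappa\le19/18$ for $r\ge2$.

At $r=2$, (3) gives
$$\eta\,\frac{3-z}{1-z}<\frac{1-27\delta^3}{27}\le\frac{1-3z/2}9\le\frac{(1-z)^2}8 .$$
Hence $\kappa(r)\le\kappa(2)\le1/2$ for $r\le2$.

(f) We have $R_1=\frac\eta\delta\big(\frac1{2d}+\frac{1-z^2}{2d^3}-1\big)$, and $d^2$ is affine in $s$. So $\Gamma$ and $R_1$ are convex in $s$. Both are nonpositive for $s\le0$, and the upper bounds follow.

For the lower bound on $\Gamma$, use $d^{-3}-1\ge-\frac32(d^2-1)$. For $R_1$, use the tangent at $s=0$. Its value there is at least $-\frac32\eta\delta r^2$, and its slope is $\eta r(2-z^2)(1+z^2)^{-5/2}\in[0,2\eta r]$. ∎

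## 3. Retrograde orbits are roughly circular

Set
$$p=\dot Q+i\omega Q,\qquad \ell=Q_2p_1-Q_1p_2,\qquad k=\ell/r,\qquad\alpha=\dot r.$$
Thus $\ell$ is the clockwise angular momentum, $p=(\alpha-ik)e^{i\theta}$, and $r\dot\theta=-(k+\omega r)$. When $\ell\ge0$ we have $|p|\le v$.

The Laplace–Runge–Lenz vector is
$$\mathbf e=e_1+ie_2=i\ell p-Q/r=(e_r+ie_t)e^{i\theta},\qquad e_r=\ell^2/r-1,\quad e_t=\ell\alpha .$$
From (1),
$$\dot\ell=Q_2\Gamma,\qquad \dot{\mathbf e}=-i\omega\mathbf e+i\dot\ell p+i\ell\nabla R,\tag{6}$$
$$|p|^2=2/r-1-2\omega\ell+2R,\qquad 1-|\mathbf e|^2=\ell^2(1+2\omega\ell-2R).\tag{7}$$

Parametrize a retrograde orbit so that $Q(-t)=\overline{Q(t)}$, the minimal period is $2T$, and $Q(0)<0<Q(T)$. The curve is simple and clockwise, so $Q_2>0$ on $(0,T)$. It crosses the axis perpendicularly at $0$ and $T$. By symmetry it suffices to study $[0,T]$.

**Lemma 3.** *On a retrograde orbit, $\ell>0$.*

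*Proof.* Let $t_0$ be the last time in $[0,T]$ with $Q_1=0$. Following Birkhoff, consider $\dot Q_1-2\omega Q_2$, which vanishes at $T$. On $[t_0,T]$, Lemma 2(f) bounds its derivative:
$$\partial_{Q_1}\Omega\le s\,\Omega_r(r,0)=-s\,\frac{f_0+v_0^2}{2r}\le-0.6\,\frac{sv_0}r\le-0.6\Big|\frac{d}{dt}\sin\theta\Big|.$$
Here $f_0+v_0^2\ge1.2v_0$ follows from Lemma 2(b) for $r\le5/3$, and from Lemma 2(d) otherwise. Hence $p_1\ge0.6\sin\theta$ on $[t_0,T]$, and $\ell(t_0)>0$.

At a first zero of $\ell$ after $t_0$, (6) would force $\Gamma\le0$, that is, $s\le\delta r/2<1/2$. But then
$$\ell/r\ge0.6\sin^2\theta-s|p|\ge0.45-1.225/6>0,$$
a contradiction.

Going backward from $t_0$, we have $\Gamma\le0$ in the second quadrant. So $\ell\ge\ell(t_0)$ and $\dot\theta<0$ there, and the orbit stays in that quadrant back to time $0$. ∎

We record two bounds valid wherever $\ell>0$. First,
$$\ell^2\le(1+1.31\beta)^{-1}\ \text{ if }r\le\tfrac43,\qquad \ell^2\le(1+1.49\beta)^{-1}\ \text{ if }r\le1.\tag{8}$$
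This is trivial if $\ell\le0.92$, and otherwise follows from (3), (7) and $R\le\varepsilon r^2$. Second, $1+e_r\le rv_0^2$ gives
$$-e_r\ge r-1-\tfrac{r^3}{27}\ge0.245\ \text{ if }\tfrac43\le r\le2,\qquad -e_r\ge\tfrac{19}{27}\ \text{ if }r\ge2.\tag{9}$$

The next lemma says that a large eccentricity vector precesses clockwise. Put
$$g=e_2+\varepsilon\ell Q_2,\qquad E_0=0.1+0.5\beta .$$

**Lemma 4.** *Suppose $\ell>0$ and $|\mathbf e|>E_0$. Then $\varepsilon\ell r\le0.14|\mathbf e|$. If also $g=0$, then $e_1\dot g<0$.*

*Proof.* The first claim follows from (8) for $r\le4/3$, and from (9) and $\ell\le1.225$ otherwise.

Let $g=0$. Then $|e_1|\ge0.99|\mathbf e|$ and $\ell(p_1+\varepsilon Q_2)=\sin\theta$. Using (6) and $\ell p_2=-e_1-s$, we find
$$\dot g=-(\omega+\varepsilon)e_1+\Big[\Gamma\,\frac{r(1-s^2)}\ell+\ell R_1-\varepsilon s(1+\omega\ell r)\Big].$$
Write the bracket as $\varepsilon M\operatorname{sign}e_1$. It suffices to prove
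$$M<0.99(1+\omega/\varepsilon)|\mathbf e|.\tag{10}$$
By (3), the right side exceeds $9.1|\mathbf e|$. Put $y=r/\ell^2=1/(1+e_r)$.

*Case $e_1s\le0$.* Lemma 2(f) and $\eta\delta\le\varepsilon/8$ give
$$M\le|s|(1+\omega\ell r)+\tfrac3{16}r^2\big(\ell+r(1-s^2)/\ell\big).$$
Since $r(1-s^2)/\ell=Q_2(p_1+\varepsilon Q_2)\le1.342$, we get $M\le1+0.236r+0.482r^2$. This convex function is less than $2.18$ at $r=4/3$ and less than $6.05$ at $r=3$. Comparing with the concave bound in (9) proves (10) for $r\ge4/3$. The bound $2.18$ also proves (10) when $r\le4/3$ and $|\mathbf e|\ge1/4$.

In the remaining situation, $\ell\le1$ and $r\le y\le(1-|\mathbf e|)^{-1}\le4/3$. Therefore
$$M\le|s|(1+\tfrac43\omega)+\tfrac3{16}y^2\big(1+y(1-s^2)\big)\le\tfrac{19}{16}+\tfrac43\omega+\tfrac7{12}|\mathbf e|.$$
Here the middle expression increases with $|s|$, and $y^2\le1+\frac{28}9|\mathbf e|$. Now (10) follows from
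$$\omega\big(0.99|\mathbf e|/\varepsilon-\tfrac43\big)+\big(0.99-\tfrac7{12}\big)|\mathbf e|\ge\frac{0.0925}\beta+0.503-1.05\beta>1.19>\tfrac{19}{16}.$$

*Case $e_1s>0$.* Here $e_r\ge|e_1s|-\varepsilon\ell r\ge-0.048$, so $r<4/3$ by (9). Then (8) gives $r=\ell^2y\le1$. It follows that $y\le1.014$, and that $y\le1$ if $|s|\ge1/7$.

Put $H=|s|(2+3y(1-s^2))$. By Lemma 2(f), $M+|s|$ is at most $\ell rH$ if $s>0$. If $s<0$, it is at most $\ell r(1-2\delta)\big(H+\frac32\delta(1+y)\big)$. In both cases $M\le\ell^3y\max(H,1.52)-|s|$.

If $|s|\ge1/7$, then $yH-|s|\le|s|(4-3s^2)\le16/9$. Otherwise $yH<1$. So by (8),
$$M\le\tfrac{16}9\ell^3\le\tfrac{16}9(1+2.235\beta)^{-1}.$$
The function $(1+2.235\beta)(1+0.935/\beta)(0.1+0.5\beta)$ decreases on $(0,0.114]$ and exceeds $1.81$ there. Since $0.99\cdot1.81>16/9$, this proves (10). ∎

**Lemma 5.** *On a retrograde orbit, $|\mathbf e|\le E:=0.1+1.53\beta<0.2745$ and $r\le1.1$.*

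*Proof.* *Step 1: $|\mathbf e|\le E_0$ at some point.* Suppose not.

At a zero of $\alpha$, the derivative $\dot\alpha$ has the sign of $e_r$. For $r\le4/3$ this follows from $r^2\dot\alpha=e_r+r^2R_r$ and $|r^2R_r|\le0.062$. For $r\ge4/3$ we have $e_r<0$, and Lemma 2(a), (b), (d) give
$$r\dot\alpha=k^2-\omega^2r^2+r\Omega_r\le(v_0^2-f_0)/2<0 .$$

At a zero of $\alpha$ in $(0,T)$, the function $g=(e_r+\varepsilon\ell r)\sin\theta$ also has the sign of $e_r$. At a zero of $g$ in $(0,T)$, we have $\ell\alpha=-(e_1+\varepsilon\ell rs)\sin\theta$, which has the sign of $\dot g$ by Lemma 4. So $g\alpha$ has positive derivative at each of its zeros in $(0,T)$.

Both $g$ and $\alpha$ vanish at $0$ and $T$. At $t=0$ we have $e_r=-e_1$, so $\dot g\dot\alpha>0$. At $t=T$ we have $e_r=e_1$, so $\dot g\dot\alpha<0$. Thus $g\alpha$ is positive near $0$ and negative near $T$, a contradiction.

*Step 2: $|\mathbf e|\le E$ implies $r<1.1$.* From $0.7255\le\ell^2/r\le rv_0^2$ we get $r\le1.4$. If $r\ge1.1$, then $\ell\ge0.8933$, and (7) gives
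$$r-1-E+1.67\beta r-2\beta^2r^3\le0 .$$
The left side increases on $[1.1,1.4]$. At $r=1.1$ it equals $\beta(0.307-2.662\beta)>0$, a contradiction.

*Step 3: propagation.* Assume $|\mathbf e|\le E$, and put $\zeta=e_t^2/(2+2e_r)\le0.052$. By (6),
$$\tfrac12\tfrac d{dt}|\mathbf e|^2=k\big[e_t\,rR_r-2(e_r+\zeta)R_\theta\big].$$
Cauchy–Schwarz, (4) and $\ell\le1$ give, where $\mathbf e\ne0$,
$$\Big|\frac{d|\mathbf e|}{d\theta}\Big|\le\varepsilon W(\theta)\frac{Kr^3}{1+\omega r^2},$$
with
$$K=\frac{|e_r+\zeta+ie_t|}{|\mathbf e|},\qquad W=\sum\lambda_n\,0.55^{n-2}\,|nP_n+2i\partial_\theta P_n| .$$

If $e_r\le-\zeta/2$, then $K\le1$. Otherwise $e_r\ge-0.026$, so $r\le1.027$ and $K\le1.15$. In both cases $Kr^3/(1+\omega r^2)\le1.331/(1+1.21\omega)$.

The mean square of $|nP_n+2i\partial_\theta P_n|$ over $[0,\pi]$ is $47/8$ for $n=2$ and $621/64$ for $n=3$. For $n\ge4$ use $2n\cdot0.55^{n-2}\le2.42$. Hence $\int_0^\pi W\le7.62$.

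So, as long as $|\mathbf e|\le E$, it changes by at most
$$\frac{7.62\cdot1.331\,\beta^2}{1+1.131\beta}<1.03\beta=E-E_0 .$$
Step 1 and continuity finish the proof. ∎

**Proposition 6.** *On a retrograde orbit, with $c=k+\omega r=-r\dot\theta$,*
$$0.58\le r\le1.1,\qquad c\ge0.9,\qquad \omega r\le k/4,\qquad|\alpha|\le0.286k,$$
$$v\le1.57,\qquad 0.865\le f\le1.011,\qquad 0.61\le f/c\le1.124,\qquad|\tau|\le0.052 .$$

*Proof.* By (4), $-1.331\varepsilon\le2R\le0.0315$. Also
$$|\alpha|/k=|e_t|/(1+e_r)\le E/\sqrt{1-E^2}\le0.286 .$$

By (7), $r=\ell^2/(1+e_r)\ge(0.9-1.53\beta)/(1.018+2\omega)$. This is at least $0.58$, because (3) and Cauchy–Schwarz give $1.53\beta+1.16\omega\le0.306$.

Next, (3) and (7) give
$$\ell^2(1+2\omega\ell+1.53\omega^2)\ge1-E^2\ge0.99-0.328\omega-2.68\omega^2 .$$
At $\ell=0.99-1.1\omega$ the left side is at most $0.9801-0.237\omega-3.01\omega^2$, which is smaller than the right side. So $\ell\ge0.99-1.1\omega$. The function $\ell/r+\omega r$ decreases for $r\le1.1$, so $c\ge\ell/1.1+1.1\omega\ge0.9$.

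We have $\omega r/k=\omega\ell^3/(1+e_r)^2\le\omega\ell^3/0.526$. Moreover $\omega\ell^3\le0.1312$, by (3) if $\ell\le0.88$ and by (7) otherwise. Thus $\omega r\le k/4$.

In the series for $f$, the term $n=2$ is at most $3\eta r^2$, and $\sum_{n\ge3}\lambda_n=2\delta$. Hence $f\le1+r^2(8.8\varepsilon\delta-3\delta^3)\le1.011$. From $|\partial_\theta P_2|\le3/2$ and $|\partial_\theta P_n|\le n$ we get $|\tau|\le3.3\varepsilon r^2\le0.052$.

The remaining bounds follow from Lemma 2(b) and $f/c\ge f/v\ge\sqrt{\Phi(0.58)}>0.61$. ∎

## 4. The transverse oscillator

Use Levi-Civita coordinates $Q=w^2$, and let a prime denote $2r\,d/dt$. Put
$$V=w'/w=\alpha+ib,\qquad b=r\dot\theta .$$
Then $|V|=v$, $r'=2r\alpha$ and $\theta'=2b$. Equation (1) becomes
$$w''=(-f+i\tau)w-4i\omega rw',\qquad \Sigma=\{|w'|^2=rv^2,\ r\le\bar r\}.\tag{11}$$
Both are smooth at $w=0$. Since $f>0$, $\Sigma$ is a star-shaped sphere in $\mathbb C^2$.

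Fix a retrograde orbit $\gamma$. It meets each ray $\theta=\text{const}$ exactly once. A star denotes the value on $\gamma$ at the same $\theta$, and from now on $c=k_*+\omega r_*$. Thus $V_*=\alpha_*-ic$. Define
$$\xi=r-r_*,\qquad \hat c=c+2\omega\xi,\qquad Y=\alpha_*-i\hat c,\qquad Z=w'-Yw .\tag{12}$$

Write $Z=w\Delta$, where
$$\Delta=V-Y=A+iB,\qquad A=\alpha-\alpha_*,\qquad B=b+\hat c .$$
We have $\hat c\ge k_*-\omega r_*>0$. Along each ray $|Y|$ increases and $v$ decreases, and they agree at $r_*$. So for $w\neq0$, $Z$ vanishes exactly on $\tilde\gamma$.

**Proposition 7.** *There is $c_1>0$ such that $N:=\operatorname{Im}(\bar ZZ')/r\ge c_1|\Delta|^2$ on $\Sigma\cap\{w\ne0\}$.*

*Proof.* By (11),
$$Z'/w=-f+i\tau-YV+(4\omega r-2Y_\theta)b .$$
The function $Y_\theta$ depends only on $\theta$. It is determined by the fact that $Z'=0$ on $\tilde\gamma$:
$$4\omega r_*-2Y_\theta=(-f_*+i\tau_*-V_*^2)/c .$$
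With $\sigma_0=f_*/c$ and $\tilde\tau=\tau+\tau_*b/c$, substitution gives
$$Z'/w=-(f+\sigma_0b)+i\tilde\tau-V_*(\alpha+\alpha_*b/c)+2\omega\xi(b+i\alpha).$$

Set
$$\hat x=\alpha_*/\hat c,\qquad\tilde A=A+\hat xB=\alpha+\hat xb,\qquad\nu=1-\frac{\alpha_*^2}{c\hat c}\in(0,1],\qquad\sigma=\sigma_0-2\omega\xi\nu .$$
Multiplying by $\bar\Delta$ and taking imaginary parts yields the basic identity
$$N=\hat c\tilde A^2+B(f+\sigma b)+A\tilde\tau .\tag{13}$$

We use it in two forms. If $B>0$, completing the square gives
$$N\ge B\Big[f+\sigma b-|\hat x\tilde\tau|-\frac{\tilde\tau^2}{4\hat cB}\Big].\tag{14}$$
If $r\le5/3$, put $B_0=b+c=B-2\omega\xi$. Then Lemma 2(c) gives
$$N\ge\hat c\tilde A^2+B(f_*+\sigma b)+\frac{\tau_*}cAB_0-\frac{|r^2-r_*^2|}9|\Delta|,\tag{15}$$
where
$$f_*+\sigma b=\sigma_0B_0-2\omega\xi\nu b=\sigma B-2\omega\xi(\sigma_0-\nu\hat c).\tag{16}$$

By Proposition 6, $|\tau_*|/c\le\min(0.058,\,0.061\sigma_0)$. For $\xi\ge0$ we also have $\hat c\ge0.9$ and $|\hat x|\le0.286$.

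**Case 1: $r\ge5/3$.** Here $|\sigma|\le1.124$ and $B\ge0.9-v_0$. Lemma 2 gives the following bounds.

| range | $v_0\le$ | $4\hat cB\ge$ | $\tau^2\le$ | $f_0\ge$ |
|---|---|---|---|---|
| $5/3\le r\le2$ | $0.551$ | $1.25$ | $2S$ | $1.25v_0$ |
| $r\ge2$ | $0.385$ | $1.85$ | $4.23S$ | $1.44v_0$ |

We have $|\tilde\tau|\le|\tau|+0.058v$, so $\tilde\tau^2\le1.25\tau^2+0.017v^2$. In both ranges, therefore, $\tilde\tau^2/(4\hat cB)\le3S+0.008v$. By Lemma 2(a), the bracket in (14) is at least
$$f_0-1.15v-0.286|\tau| .$$

Since $v^2+S=v_0^2$, Cauchy–Schwarz bounds $1.15v+0.286|\tau|$ by $1.22v_0$ in the first range and by $1.30v_0$ in the second. As $f_0>0$, we get $N>0$. Compactness gives a uniform bound.

**Case 2: $r_*\le r\le5/3$.** First suppose $b\ge0$. Then $\sigma>0$, $B\ge0.9$ and $f\ge0.69$. Lemma 2(c) with $\tilde r=0$ gives $|\tau|\le25/81$, so $|\tilde\tau|\le0.4$. The bracket in (14) exceeds $0.5$, which suffices.

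Now suppose $b\le0$. Put $u=v_*-v\ge0$ and $r_m=(r+r_*)/2\le1.3834$. We have
$$-v_r=\frac{f+v^2}{2rv}\ge\frac{\sqrt f}r\ge\sqrt{r^{-2}-1/9}.\tag{17}$$
The last function is convex for $r^2<6$, so $u\ge0.887\,\xi/r_m$. Consequently
$$2\omega\xi\le0.61u,\qquad\frac{r^2-r_*^2}9\le0.2506\,r_m^2u\le\min\Big(0.48,\ 0.53\frac{f_*}{v_*}\Big)u .\tag{18}$$

For the last bound we used
$$f_*/v_*\ge\sqrt{\Phi(r_*)}\ge0.25+0.61r_*\ge\frac{0.2506}{0.53}\Big(\frac{r_*+5/3}2\Big)^2 .$$
Each of the last two inequalities reduces to positivity of a concave polynomial, and holds at $r_*=0.58$ and $r_*=1.1$.

Let $x=|\alpha_*|/c\le0.286$ and $\rho=v_*/c=\sqrt{1+x^2}\le1.041$. The inequality $\operatorname{Re}(V\overline{V_*})\le vv_*$ gives
$$\rho u\le B_0+x|A| .\tag{19}$$

*Subcase $B_0\le0$.* Then $u+|B_0|\le x|A|$. Hence $|B|\le x|A|$, $|\tilde A|\ge(1-x^2)|A|$ and $|\Delta|\le\rho|A|$. By (16), for either sign of $B$,
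$$B(f_*+\sigma b)\ge-1.57\cdot0.61\,u|B_0|\ge-0.02A^2 .$$
So (15) and (18) give
$$N\ge(0.758-0.02-0.017-0.143)A^2\ge0.5|\Delta|^2 .$$

*Subcase $B_0>0$.* Then $B\ge B_0$, and $B(f_*+\sigma b)\ge\sigma_0BB_0$ by (16). Put $a=|\tilde A|$, so that $|A|\le a+xB$ and $|\Delta|\le a+1.041B$.

Inserting $B\le B_0+0.61u$ in (19) gives $0.95\rho u\le\rho^2B_0+xa$. Therefore
$$u\le\frac\rho{0.95}(B_0+0.265a),\qquad B\le1.67B_0+0.18a .$$
Since $f_*/v_*=\sigma_0/\rho$, (18) now gives
$$\frac{r^2-r_*^2}9|\Delta|\le0.558\sigma_0(B_0+0.265a)(a+1.041B)\le\sigma_0\big(0.581BB_0+0.816aB_0+0.176a^2\big).$$
Also $|\tau_*AB_0|/c\le\sigma_0(0.061aB_0+0.018BB_0)$ and $\hat c\ge0.8\sigma_0$. So (15) yields
$$N/\sigma_0\ge0.62a^2-0.88aB_0+0.4B_0^2 .$$
This form is positive definite, and $|\Delta|\le2(a+B_0)$.

**Case 3: $r<r_*$.** Here $\sigma\ge\sigma_0\ge0.61$, and $k_*\ge0.8c\ge0.72$. We use two ranges, with the following bounds and constants.

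| range | $\hat c\ge$ | $\lvert\hat x\rvert\le$ | $\Lambda$ | $L$ | $J$ |
|---|---|---|---|---|---|
| $r\ge r_*/2$ | $k_*\ge0.72$ | $0.286$ | $0.48$ | $0.93$ | $2/9$ |
| $r\le r_*/2$ | $\frac34k_*\ge0.54$ | $0.382$ | $0.39$ | $1.28$ | $1/6$ |

In each range $\Lambda+\Lambda\hat x^2/(1-\Lambda/\hat c)\le0.6<\sigma$. Minimizing over $A$ then shows
$$\hat c\tilde A^2+\sigma B^2\ge\Lambda|\Delta|^2 .$$

By (17), $v-v_*\ge0.93\log(r_*/r)\ge L|\xi|/r_*$. Also $v_*-|Y|\ge2\omega|\xi|/\sqrt{1+\hat x^2}\ge1.86\omega|\xi|$. Hence
$$|\Delta|\ge v-|Y|\ge(L+1.86\omega r_*)\,|\xi|/r_* .$$

Next, $\nu\hat c=\hat c-\alpha_*^2/c$ lies between $0.48$ and $v_*$, and $r_*v_*\le1.03$ by Lemma 2(b). So $r_*|\sigma_0-\nu\hat c|\le0.71$. Together with $r_*|\tau_*|/c\le0.064$, this gives
$$r_*\big|(\sigma_0-\nu\hat c)B+\tau_*A/c\big|\le0.72|\Delta| .$$

Finally, $|\tau_*AB|/c\le0.029|\Delta|^2$ and $(r+r_*)/9\le Jr_*$. Inserting these bounds in (15) and (16), we obtain
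$$\frac N{|\Delta|^2}\ge\Lambda-0.029-\frac{Jr_*^2+1.44\omega}{L+1.86\omega r_*}.$$

The fraction is at most $0.42$ in the first range and at most $0.29$ in the second. Indeed, after clearing the denominator each claim is convex in $r_*$ and affine in $\omega$. It is therefore enough to check $r_*\in\{0.58,1.1\}$ and $\omega\in\{0,0.1925\}$. Thus $N\ge0.03|\Delta|^2$. ∎

## 5. Proof of Theorem 1

**Smoothing at collisions.** Proposition 7 says that $(\arg Z)'\ge c_1$ wherever $w\ne0$ and $Z\neq0$. At $w=0$, the function $Z$ need only be Lipschitz, so we modify it there.

Write $Y=Y_0(\theta)-2i\omega r$. Replace $Y_0$ by $\chi Y_0-(1-\chi)i$, where the cutoff $\chi(r)\in[0,1]$ vanishes near $0$ and equals $1$ for $r\ge r_\chi$. The new $Z$ is smooth and odd.

As $w\to0$ we have $|w'|^2\to2$ and $w''=O(|w|)$. Therefore
$$\operatorname{Im}(\bar ZZ')=\chi I+(1-\chi)|w'|^2+O(|w|)+O(r|d\chi/dr|),$$
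where $I=-\operatorname{Im}\big(\overline{w'}(Y_0w'+2bw\,\partial_\theta Y_0)\big)$ and the implied constants do not depend on $\chi$.

Taking $\chi\equiv1$ and using Proposition 7 shows that $I\ge c_1$ for small $w\neq0$. A logarithmic cutoff makes both $r_\chi$ and $\sup r|d\chi/dr|$ arbitrarily small. For such a cutoff, $Z$ has no new zeros, and $(\arg Z)'\ge c_0>0$ on $\Sigma\setminus\tilde\gamma$.

**The open book.** Near $\tilde\gamma$, use $(\theta,r,\arg V)$ as local coordinates on $\Sigma$. On $\tilde\gamma$, the derivative of $\Delta$ with respect to $\arg V$ is $iV_*$. Its derivative with respect to $r$ has component $v_r-2\omega c/v_*<0$ along $V_*$. So $0$ is a regular value of $Z$. Since $\arg Z$ is a submersion off $\tilde\gamma$, it defines an open book with binding $\tilde\gamma$.

Project radially to the unit sphere of $\mathbb C^2$. The curves $(w,hw')$, with $(w,w')\in\tilde\gamma$ and $h\in[0,1]$, remain embedded because $\arg w$ parametrizes $\tilde\gamma$. They give an isotopy from $\tilde\gamma$ to a great circle, so $\tilde\gamma$ is unknotted.

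Hence $\arg Z$ induces an isomorphism $\pi_1(\Sigma\setminus\tilde\gamma)\to\mathbb Z$. The pages are then connected and simply connected, so they are disks.

The flow is transverse to the interior of every page. Every orbit other than $\tilde\gamma$ meets every page in each interval of regularized time of length $2\pi/c_0$. So each page is a global surface of section.

Since $Z$ is odd, the antipodal map exchanges opposite pages. Thus $\arg Z^2$ defines the rational open book on $\mathbb{R}P^3$.

**Existence.** This is due to Birkhoff [B]. Our bounds also give a short proof.

Fix $\delta$ and decrease $\eta$ to $0$, keeping $\omega^2=\eta+\delta^3$. Condition (2) persists. Shoot perpendicularly and clockwise from $Q=-r_L$ in the Hill region. Consider the open set of $(\eta,r_L)$ for which the orbit reaches $\theta=0$ without collision and with $\dot\theta<0$. On this set let $F$ be the radial velocity on arrival. The zeros of $F$ are the retrograde orbits.

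At $\eta=0$, $\ell$ is constant on such an orbit, and it is positive by the first part of the proof of Lemma 3. So $0<\omega T<\pi$. Since $\dot{\mathbf e}=-i\omega\mathbf e$ and $\mathbf e$ is real at both ends, we get $\mathbf e=0$. By (7), there is exactly one such circular orbit.

Near this orbit, $\ell F=-\mathbf e(0)\sin\omega T$ and $\mathbf e(0)=r_L(1+2\omega\ell)-1$. By (7), $\ell$ is stationary in $r_L$ at the circular orbit. So this zero of $F$ is simple.

By Proposition 6, the zero set of $F$ is compact along the whole homotopy. Invariance of the degree gives a zero at the original value of $\eta$. ∎

The following consequence was Birkhoff's motivation for the conjecture.

**Corollary 8.** *For every mass ratio and subcritical energy, every periodic orbit in $\Sigma\setminus\tilde\gamma$ links $\tilde\gamma$ nontrivially, and some periodic orbit meets each page exactly once.*

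*Proof.* Up to a fixed sign, the linking number is the winding number of $Z$, which is positive. The return map of an open page preserves orientation and the finite area induced by the symplectic form. By Brouwer's translation theorem, such a map of an open disk has a fixed point. ∎
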